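\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,url,hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]

\numberwithin{equation}{section}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\sgn}{sgn}

\title[Exponential growth on Kerr--de Sitter]%
{The critical rotation speed\\
for exponential growth of defocusing waves\\
on Kerr--de Sitter black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine for which Kerr and Kerr--de Sitter black holes a
defocusing, conformally invariant cubic wave system can have
exponentially growing solutions, apart from one critical curve of
parameters. On one side of this explicit algebraic curve, the energy of
every solution of every such system grows at most linearly. On the
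other side, some such system has a smooth solution which grows
exponentially at every point, although linear waves decay. For Kerr,
the threshold is $|a|/M_0=((9-3\sqrt6)/2)^{1/2}=0.9087\ldots$
\end{abstract}

\maketitle

This paper concerns large solutions of defocusing cubic wave equations
outside a rotating black hole. Let $g$ be a subextremal Kerr--de Sitter
metric with mass $M_0$, rotation parameter $a\neq0$, and cosmological
constant $\Lambda\geq0$; the Kerr metric $\Lambda=0$ is included. Let
$M=\{r_-\leq r\leq r_+\}$ be the domain of outer communications together
with its future boundary. This boundary consists of the event horizon
and the cosmological horizon, the latter being replaced by null
infinity if $\Lambda=0$. With $\rho^2=r^2+a^2\cos^2\theta$, the metric
$\hat g=\rho^{-2}g$ is smooth on $M$, and there is a time function $t_+$
with compact spacelike level sets $\Sigma_t$; see Section~1.1.

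A \emph{defocusing potential} is a function $F$ on $\mathbb R^n$ which
is homogeneous of degree 4, and smooth and positive away from the
origin. We consider the conformally invariant equation
\begin{equation}\label{e:main}
\Box_gu={2\Lambda\over3}u+\nabla F(u),
\end{equation}
in signature $(-+++)$. For $F=|u|^4/4$, this is the usual defocusing
cubic wave equation. The regularity of solutions and their energy are
measured in terms of $\hat u=\rho u$:
$$
E(t)=\int_{\Sigma_t}|\partial\hat u|^2+|\hat u|^4,
$$
where $\partial$ stands for all first derivatives in a stationary frame
on $M$. Put
$$
\mathcal D=27M_0^4-36(1-\alpha)a^2M_0^2+4(1+\alpha)^2a^4,\qquad
\alpha={\Lambda a^2\over3}.
$$
Our main result is the following

\begin{theo}\label{t:main}
1. Assume that $\mathcal D>0$. Then for every defocusing potential $F$
there is a constant $C$ such that every solution of~\eqref{e:main} with
$\hat u\in C^2(M\cap\{t_+\geq0\})$ satisfies
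$$
E(t)\leq C(E(0)+1+t),\quad t\geq0.
$$

2. Assume that $\mathcal D<0$. Then for every sufficiently small
$\gamma>0$ there exist $n$, a defocusing potential $F$ on $\mathbb R^n$,
a constant $c>0$, and a solution of~\eqref{e:main} with
$\hat u\in C^\infty(M\cap\{t_+\geq0\})$ such that
$$
|\hat u|=c\,e^{\gamma t_+}\quad\text{everywhere}.
$$
In particular, $E(t)\geq c'e^{4\gamma t}$ for some $c'>0$.
\end{theo}

For $\Lambda=0$, part~1 applies when $|a|<a_*$ and part~2 when
$a_*<|a|<M_0$, where
$$
a_*=\Big({9-3\sqrt6\over2}\Big)^{1/2}M_0=0.9087\ldots\,M_0.
$$
By continuity, both cases also occur for small $\Lambda>0$. The growth
in part~2 is a purely nonlinear effect, since solutions of the
linearization of~\eqref{e:main} at zero decay on every subextremal black
hole (see the references below).

The threshold has a geometric meaning: $\mathcal D>0$ exactly when some
Killing field is timelike at all radii between the two circular photon
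orbits, endpoints included. The mechanism behind it is the Penrose
process with collisions~\cite{pe,p-s-k}, and it is already visible at
the level of stress-energy tensors. We call a symmetric 2-tensor on
$(M,\hat g)$ \emph{radiative} if it is nonnegative, trace-free, and
divergence-free. Examples are given by ultrarelativistic perfect fluids,
and by gases of massless particles with any collision law which
conserves energy and momentum.

\begin{theo}\label{t:tensor}
1. If $\mathcal D>0$, then there is a smooth stationary future timelike
vector field $X$ on $M$ such that, for every $C^1$ radiative tensor $T$,
the flux of $T(X,\cdot)$ through $\Sigma_t$ is nonincreasing in $t$.

2. If $\mathcal D<0$, then for every sufficiently small $\sigma>0$ there
is a smooth positive definite radiative tensor $T$ on $M$ with
$\mathcal L_{\partial_t}T=\sigma T$. In particular, no field $X$ as in
part~1 exists.
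\end{theo}

The field $X$ is constructed in Section~2.1. It is Killing near the
trapped set. Toward the horizons, we continue it by two explicit fields,
modeled on particles released from the edge of the trapping region, and
then add a red-shift term as in~\cite{d-r} (at null infinity, an $r^p$
term as in~\cite{d-r2}). Currents which degenerate on a neighborhood of
the trapped set were used for slowly rotating Kerr black holes by
Dafermos, Holzegel, Rodnianski, and Taylor~\cite{dhrt}. The new point
here is that the construction reaches the exact threshold.

Theorem~\ref{t:tensor}, part~2, is proved in Section~3.1. It rests on a
ring of radiation between the photon orbits which is held together by
the collisions of prograde and retrograde particles. In Section~3.2, we
turn the resulting tensor into a solution of~\eqref{e:main} whose
frequency grows exponentially. The idea of choosing the stress-energy
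tensor first, and recovering $u$ and $F$ from the Nash embedding
theorem, is due to Tao~\cite{tao}, who used it to obtain blowup for
supercritical systems on Minkowski space. Our equation is subcritical,
and we need in addition rapidly oscillating phases and their
conservation laws.

As in~\cite{tao}, the number $n$ in Theorem~\ref{t:main}, part~2, is
large, and $F$ is not explicit; it depends on the black hole and on
$\gamma$. We do not prove growth for the scalar equation. We also leave
open the case $\mathcal D=0$, and whether the factor $t$ in part~1 can
be removed.

Exponential decay of linear waves on slowly rotating Kerr--de Sitter
black holes, up to and beyond the horizons, was proved by
Dyatlov~\cite{dy1,dy2}; see also Vasy~\cite{va}. It now holds in the
full subextremal range, including the conformal mass in~\eqref{e:main},
by the work of Petersen and Vasy~\cite{p-v} and the mode stability
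theorem of Hintz~\cite{hi}. Decay for $\Lambda=0$ is due to Dafermos,
Rodnianski, and Shlapentokh-Rothman~\cite{drsr}, and small solutions of
nonlinear equations are treated in~\cite{dhrt,dhrt2}. For large
solutions of defocusing equations, see~\cite{b-s,m-w-y} for decay on
Schwarzschild and Nicolas~\cite{ni} for global existence on Kerr. Decay
estimates on rotating black holes use frequency decompositions or
hidden symmetries (for a recent example see~\cite{h-k}), and
Alinhac~\cite{al} showed that classical multipliers cannot give a
Morawetz estimate near the trapped set. Theorem~\ref{t:tensor} finds the
rotation speed at which they stop giving even a monotone energy. The
linear instabilities caused by an ergoregion which are constructed
in~\cite{fr,sr,mo} need the absence of a horizon, a large enough mass
term, or an external potential.

\section{Kerr--de Sitter metric and its null geodesics}

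\subsection{The metric}
Reversing the sign of $\varphi$, we assume that $a>0$. Put
$x=\cos\theta$ and
$$
\Delta=(r^2+a^2)\Big(1-{\Lambda r^2\over3}\Big)-2M_0r,\qquad
\Pi=(1-x^2)(1+\alpha x^2).
$$
If $\Lambda>0$, subextremality means that $\Delta$ has four distinct real
roots, and $0<r_-<r_+$ are the two largest ones. If $\Lambda=0$, it means
that $a<M_0$; then $r_-$ is the larger root and $r_+=\infty$. For a
covector $\xi$ in Boyer--Lindquist coordinates, write
$$
\omega=(1+\alpha)\xi_t,\quad \eta=(1+\alpha)(a\xi_t+\xi_\varphi),\quad
K=r^2\omega+a\eta,\quad H=\eta-ax^2\omega.
$$
The dual metric of $\hat g=\rho^{-2}g$ is
\begin{equation}\label{e:p}
p=\Delta\xi_r^2-{K^2\over\Delta}+L,\qquad L=\Pi\xi_x^2+{H^2\over\Pi},
\end{equation}
and the volume density of $\hat g$ is a constant multiple of $\rho^{-2}$.
We also use
$$
q=2\Delta-{r\Delta'\over2}=(1-\alpha)r^2-3M_0r+2a^2,\qquad
\lambda={\sqrt\Delta\over r^2}.
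$$
At $r=r_-$, the functions $\Delta'$, $r\Delta'-\Delta$, and $-q$ are
positive. This gives
\begin{equation}\label{e:r-bounds}
\alpha<1,\qquad r_->{M_0\over1-\alpha},\qquad r_->a,\qquad
3M_0r_->2a^2.
\end{equation}
Consequently, for $r_-<r<r_+$,
\begin{equation}\label{e:delta-bounds}
\Delta<(1-\alpha)r^2,\qquad 2a\sqrt\Delta<(1-\alpha)r^2+a^2,\qquad
r^2\Pi\leq(1-x^2)\rho^2,
\end{equation}
where the last inequality uses $\Lambda r^2<3$.

Since $q$ is negative at $r_-$ and positive near $r_+$, it has a single,
simple zero in between. As $\lambda'/\lambda=-q/(r\Delta)$, the function
$\lambda$ has a unique, nondegenerate maximum $\lambda_0$, and
$\lambda_0<1/a$. Thus $b=\sgn(q)(1-\lambda^2/\lambda_0^2)^{1/2}$ is a
smooth function of $y=1/r\in[1/r_+,1/r_-]$, equal to $\pm1$ at $r_\pm$.
Define $t_+$ and $\varphi_+$ by
$$
dt_+=dt-{(1+\alpha)(r^2+a^2)b\over\Delta}\,dr,\qquad
d\varphi_+=d\varphi-{(1+\alpha)ab\over\Delta}\,dr.
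$$
In the coordinates $(t_+,y,x,\varphi_+)$, we have
\begin{equation}\label{e:p-regular}
p=\lambda^2\xi_y^2+2b\hat K\xi_y-\lambda_0^{-2}\hat K^2+L,\qquad
\hat K=K/r^2=\omega+ay^2\eta.
\end{equation}
Hence $\hat g$ is a smooth Lorentzian metric on
$$
M=\mathbb R_{t_+}\times\Sigma,\qquad
\Sigma=[1/r_+,1/r_-]_y\times\mathbb S^2,
$$
and on a neighborhood of $M$. The covector $dt_+$ is timelike because
$\lambda_0<1/a$. The boundary of $M$ is null, and future directed causal
curves can only leave $M$ through it.

From now on, all geometric operations refer to $\hat g$. We write the
volume form as $dt_+\,dV$, and call an object \emph{invariant} if it is
preserved by $\partial_t$ and $\partial_\varphi$. By conformal
covariance, \eqref{e:main} is equivalent to
\begin{equation}\label{e:conformal}
(\Box-\mathsf R)\hat u=\nabla F(\hat u),
\end{equation}
where $6\mathsf R$ is the scalar curvature of $\hat g$.

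\subsection{Null geodesics and the threshold}
We describe a future directed null geodesic with velocity $V$ by the
covector $\xi=-\hat g(V,\cdot)$, which we call \emph{future null}. A dot
denotes the derivative along the geodesic. The quantities $\omega,\eta,L$
are conserved, $K>0$ in the interior of $M$, and
$\dot r^2=K^2-L\Delta$. With $k=K/\sqrt\Delta$, and with $\partial_r$
taken at fixed $\omega,\eta$, we have
\begin{equation}\label{e:k}
\sqrt\Delta\,\partial_rk={q\over r\sqrt\Delta}\,k-{2a\over r}\,\eta,
\qquad
\Big({\dot r\over\sqrt\Delta}\Big)^{\!\cdot}=k\sqrt\Delta\,\partial_rk.
\end{equation}
Note also that
\begin{equation}\label{e:eta}
\rho^2\eta=r^2H+ax^2\sqrt\Delta\,k,\qquad H^2\leq\Pi L,\qquad L\leq k^2.
\end{equation}
Since $\sqrt\Pi\leq1-(1-\alpha)x^2/2$, we get
$r^2\sqrt\Pi+ax^2\sqrt\Delta\leq\rho^2$ from~\eqref{e:delta-bounds}.
Therefore every future null covector satisfies
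\begin{equation}\label{e:eta-bounds}
-k\leq-\sqrt L\leq\eta\leq k.
\end{equation}

On the equator $x=0$, the null covectors with $\xi_r=\xi_x=0$ are the
multiples of the two covectors $\xi^\pm(r)$ given by
$$
(\omega,\eta)=(s_\pm(r),1),\qquad
s_\pm={-a\pm\sqrt\Delta\over r^2},\qquad
s_\pm'={1\over r^3}\Big(2a\mp{q\over\sqrt\Delta}\Big).
$$
The covectors $\xi^+$ and $-\xi^-$ are future null.

\begin{prop}\label{l:threshold}
There exist $r_-<r_1<r_2<r_+$ such that $q<-2a\sqrt\Delta$ on
$(r_-,r_1)$, $|q|<2a\sqrt\Delta$ on $(r_1,r_2)$, and $q>2a\sqrt\Delta$ on
$(r_2,r_+)$. In particular, $s_+'>0$ on $(r_-,r_2)$ and $s_-'>0$ on
$(r_1,r_+)$. Moreover,
$$
\sgn\big(s_+(r_1)-s_-(r_2)\big)=\sgn\mathcal D.
$$
\end{prop}
\begin{proof}
We have $q^2-4a^2\Delta=rP(r)$, where
$$
P(r)=(1+\alpha)^2r^3-6M_0(1-\alpha)r^2+9M_0^2r-4M_0a^2.
$$
This cubic is negative at $0$, positive at $r_-$, negative at the zero of
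$q$ in $(r_-,r_+)$, and positive near $r_+$. So its roots satisfy
$0<r_*<r_-<r_1<r_2<r_+$, which proves the first statement.

Put $y_i=1/r_i$. Both $s_+(r_1)$ and $s_-(r_2)$ are values of the function
\begin{equation}\label{e:s-value}
-{q+2a^2\over2ar^2}={3M_0y-(1-\alpha)-4a^2y^2\over2a}.
\end{equation}
Since $y_1+y_2+1/r_*=9M_0/(4a^2)$, their difference is
$$
{y_1-y_2\over2a}\big(3M_0-4a^2(y_1+y_2)\big)
={y_1-y_2\over2a}\Big({4a^2\over r_*}-6M_0\Big).
$$
It has the sign of $2a^2/(3M_0)-r_*$. By~\eqref{e:r-bounds}, we have
$2a^2/(3M_0)<r_1$, so this is the sign of
$P(2a^2/(3M_0))=2a^2\mathcal D/(27M_0^3)$.
\end{proof}

The radii $r_1$ and $r_2$ are those of the prograde and retrograde
circular photon orbits.

\subsection{Energy currents}
For an $\mathbb R^n$-valued function $\hat u$, put $m=|\hat u|^2$ and
$G=\sum_id\hat u_i\otimes d\hat u_i$. Then
\begin{equation}\label{e:identities}
\begin{aligned}
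\langle(\Box-\mathsf R)\hat u,\hat u\rangle
&=\tfrac12\Box m-\mathsf Rm-\Tr G,\\
\langle(\Box-\mathsf R)\hat u,d\hat u\rangle
&=\Div G-\tfrac12d\Tr G-\tfrac12\mathsf R\,dm.
\end{aligned}
\end{equation}
Given a vector field $X$ and a function $w$, define
\begin{equation}\label{e:B}
\begin{gathered}
B=\tfrac12\mathcal L_X\hat g+(w-\tfrac12\Div X)\hat g,\\
Z=\mathsf Rw-\tfrac12\Box w-\tfrac12\Div(\mathsf RX).
\end{gathered}
\end{equation}
If $\hat u$ solves~\eqref{e:conformal} and
$T=G-(\frac12\Tr G+F(\hat u))\hat g$, then the current
$$
J=T(X,\cdot)+\tfrac12w\,dm-\tfrac12m\,dw-\tfrac12\mathsf Rm\,\hat g(X,\cdot)
$$
satisfies, by~\eqref{e:identities} and $\hat u\cdot\nabla F=4F$,
\begin{equation}\label{e:divJ}
\Div J=B\cdot G+(\Tr B)F(\hat u)+Zm.
\end{equation}

We identify $X$ with the linear function $e=\xi(X)$ of $\xi$, and $B$ with
a quadratic form in $\xi$. Then $X$ is future timelike if and only if
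$e>0$ on future null covectors. On such covectors, $B=-\dot e$.
Conversely, every quadratic form which agrees with $-\dot e$ on the null
cone equals $B$ for a unique $w$. We will choose $w$ with the help of the
following version of Finsler's lemma.

\begin{prop}\label{l:finsler}
If a quadratic form $Q$ is positive on nonzero null covectors, then for
some $\beta\in\mathbb R$ the form $Q+\beta p$ is positive definite and has
positive trace.
\end{prop}
\begin{proof}
The form $Q$ attains a minimum $\beta_0$ on $\{p=-1\}$, say at $\xi^0$.
Then $\xi^0$ lies in the kernel of $Q+\beta_0p$. For each unit covector
$\xi$ orthogonal to $\xi^0$, we get
$(Q+\beta_0p)(\xi)=Q(\xi^0+\xi)>0$. It suffices to take $\beta$ slightly
smaller than $\beta_0$.
\end{proof}
The set of such $\beta$ is open and convex. So if $Q$ is smooth and
invariant, then $\beta$ can be chosen smooth and invariant.

\section{Proof of the linear bound}

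Throughout this section $\mathcal D>0$, and $\xi$ is future null unless
we speak of quadratic forms.

\subsection{A monotone vector field}

\begin{prop}\label{l:multiplier}
There exist a smooth invariant future timelike vector field $X$ and a
smooth invariant function $w$ on $M$ such that $B\geq0$ and
$Z^2\leq C\Tr B$.
\end{prop}
\begin{proof}
\emph{Step 1: the trapping region.}
We have $s_-(r_2)<s_+(r_1)$, $s_-(r_2)<-a/r_2^2$, and
$-a/r_1^2<s_+(r_1)$. So there is $r_0\in[r_1,r_2]$ with
$s_-(r_2)<-a/r_0^2<s_+(r_1)$. By the monotonicity of $s_\pm$, the
inequality $s_-<-a/r_0^2<s_+$ holds on $[r_1,r_2]$, and thus on a
slightly larger interval $[r_1',r_2']$. Consider the Killing field
$$
e_K=r_0^2\omega+a\eta
={r_0^2\sqrt\Delta\over r^2}\,k+a\Big(1-{r_0^2\over r^2}\Big)\eta.
$$
Our inequality says that the coefficient of $k$ exceeds the absolute
value of the coefficient of $\eta$. By~\eqref{e:eta-bounds}, $e_K$ is
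future timelike for $r_1'\leq r\leq r_2'$.

\smallskip
\emph{Step 2: two extensions.}
We treat the regions $r>r_2$ and $r<r_1$ together, with $\epsilon=1$ in
the first and $\epsilon=-1$ in the second. Put
$$
\partial=\epsilon\sqrt\Delta\,\partial_r,\quad
v={\epsilon\dot r\over\sqrt\Delta},\quad \zeta=-\epsilon\eta,\quad
\mu={|q|\over r\sqrt\Delta},\quad \nu={2a\over r}.
$$
Then $\mu>\nu$ by Proposition~\ref{l:threshold}, and
by~\eqref{e:k},
$$
k^2=v^2+L,\quad \partial k=\mu k+\nu\zeta,\quad
\partial\lambda=-\mu\lambda,\quad \dot k=v\,\partial k,\quad
\dot v=k\,\partial k.
$$
For $j\in\{0,1\}$, let $\kappa(r)$ solve $\partial\kappa=\mu\kappa+j\nu$,
with $\kappa=1$ at $r_2'$ or $r_1'$ respectively. Between that radius and
the boundary, $\kappa>1$ and we define
$$
\tau=\sqrt{\kappa^2-1},\qquad e_j=\lambda(\kappa k-\tau v-j\zeta).
$$
The function $\lambda\kappa$ is a constant plus $-\epsilon jay^2$. It is
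nondecreasing toward the boundary, and hence positive there.

Clearly $e_0>0$. We claim that $e_1\geq0$. For $\epsilon=1$, this follows
from $\kappa k-\tau v\geq\sqrt L$ and~\eqref{e:eta-bounds}. Let
$\epsilon=-1$, so that $\kappa\sqrt\Delta=a+r^2s_+(r_1')$.
By~\eqref{e:eta} and the Cauchy--Schwarz inequality, it suffices to show
$$
\Big(\kappa-{ax^2\sqrt\Delta\over\rho^2}\Big)^2\geq
\tau^2+{r^4\Pi\over\rho^4};
$$
the expression in parentheses is nonnegative. By the last inequality
in~\eqref{e:delta-bounds}, this holds if
$r^2+a^2\geq2a\kappa\sqrt\Delta$. As $s_+(r_1')<s_+(r_1)$, we only need
\begin{equation}\label{e:causal}
r^2\big(1-2as_+(r_1)\big)\geq a^2\quad\text{for }r\geq r_-.
\end{equation}
If $s_+(r_1)\leq0$, this follows from $r_->a$. Otherwise
$\Delta(r_1)>a^2$, so $(1-\alpha)r_1>2M_0$. Then~\eqref{e:s-value} gives
$2as_+(r_1)<1/2$, and also
$$
4a^2<r_1\big(3M_0-(1-\alpha)r_1\big)<{2M_0^2\over1-\alpha}<2r_-^2.
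$$
These two bounds imply~\eqref{e:causal}, and the claim is proved.

Next we show that $\dot e_j\leq0$. Put $D=\kappa v-\tau k$. Using
$\partial\tau=\kappa\,\partial\kappa/\tau$, we find
$$
(\kappa k-\tau v-j\zeta)^{\cdot}
=D\Big(\partial k-{v\over\tau}\partial\kappa\Big)
={D\over\tau}\big(-\mu D+\nu(\tau\zeta-jv)\big).
$$
Together with $\dot\lambda=-\mu\lambda v$, this gives
\begin{equation}\label{e:edot}
-{\tau\over\lambda}\,\dot e_j=(\mu-\nu)A+\nu A',
\end{equation}
where
$$
\begin{aligned}
A&=v^2-\kappa\tau kv+\tau^2k^2-j\tau v\zeta,\\
A'&=(1+j\kappa)v^2+\tau(k+\zeta)\big(\tau k-(\kappa+j)v\big).
\end{aligned}
$$
Both expressions are affine in $\zeta$.

Let $j=0$. Then $2A=v^2+D^2+\tau^2L>0$. Moreover, $A'$ equals $v^2$ at
$\zeta=-k$ and $D^2+\tau^2L$ at $\zeta=k$. Hence $\dot e_0<0$.

Let $j=1$. Since $e_1\geq0$, we have $-k\leq\zeta\leq\kappa k-\tau v$. At
the right endpoint, $A=D^2$ and $A'=(1+\kappa)D^2$. At the left endpoint,
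$A=v^2+\tau k(\tau k-(\kappa-1)v)\geq0$ and $A'=(1+\kappa)v^2$. Hence
$\dot e_1\leq0$.

At $r_1'$ and $r_2'$ we have $e_0=\lambda k$ and $e_1=\lambda(k-\zeta)$.
Since $r_1'<r_0<r_2'$, Step~1 shows that $e_K=c_0e_0+c_1e_1$ there, with
$c_0>0$ and $c_1\geq0$. Define $e_*$ to be $e_K$ on $[r_1',r_2']$, and
$c_0e_0+c_1e_1$ on each side. Then $e_*$ is continuous and positive in the
interior of $M$, and $\dot e_*<0$ outside $[r_1',r_2']$.

\smallskip
\emph{Step 3: the boundary and the junctions.}
Near a component of $\partial M$, \eqref{e:p-regular} shows that
$$
N={k-v\over\lambda}={\hat K\over\lambda_0^2(1+\epsilon b)}-\epsilon\xi_y
$$
is a smooth vector field, and
\begin{equation}\label{e:p-null}
p=L-2\hat KN+\lambda^2N^2.
\end{equation}
Since $e_j=(\kappa+\tau)^{-1}\hat K+\tau\lambda^2N-j\lambda\zeta$, the field
$e_*$ is $\lambda$ times a smooth field there. Near the boundary,
$\tau\asymp\lambda^{-1}$ and $\mu-\nu\geq c>0$. So~\eqref{e:edot} and the
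formula for $A$ with $j=0$ give
$$
-\dot e_*\geq c\lambda^2(v^2+\tau^2L)\geq c'(\hat K^2+L).
$$
Also, $\mu\lambda=|q|/r^3\geq cy$, $\nu=2ay$, and
$\zeta^2\leq C(\hat K^2+L)$ by~\eqref{e:eta}. Therefore
$$
\dot N=-\mu\lambda N^2-\nu\zeta N\leq-cyN^2+Cy(\hat K^2+L).
$$
Let $K_\partial=\omega+a\eta/r_\pm^2$ be the Killing field which agrees
with $\hat K$ on the boundary component. By~\eqref{e:p-null},
$N+K_\partial$ is future timelike on a neighborhood of that component.
Let $\chi(r)$ be a cutoff supported in a small such neighborhood, equal
to 1 near the boundary.

Choose $r_i''$ strictly between $r_i$ and $r_i'$, for $i=1,2$. On each
side, let $z(r)$ vanish at $r_i''$ and satisfy $\partial z=1$. Let
$f(r)$ equal $0$ for $z\leq0$, and $e^{-1/z}$ from $r_i''$ to slightly
beyond $r_i'$. Further out, cut $f$ off so that it vanishes near the
boundary. We have
$$
(fv)^{\cdot}=(\partial f)v^2+fk\,\partial k,\qquad
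k\,\partial k\geq(\mu-\nu)k^2>0.
$$
Now put, on each side,
$$
e=e_*+\delta\big(\chi\cdot(N+K_\partial)-fv\big).
$$
Both cutoffs act in a compact range of radii where $e_*>0$ and
$\dot e_*<0$. So for small $\delta>0$, the field $e$ is future timelike on
all of $M$, it is Killing for $r_1''\leq r\leq r_2''$, and $\dot e<0$ at
all other interior points. Near the boundary,
\begin{equation}\label{e:boundary-bound}
-\dot e\geq c(\hat K^2+L+yN^2).
\end{equation}

The field $e$ is a combination of
$\partial_t,\partial_\varphi,\partial_y$ with coefficients depending only
on $y$. These coefficients are smooth except for square root
singularities at $r_1'$, $r_2'$, and the horizons. (For $\Lambda=0$,
$\lambda$ is smooth at $y=0$.) In particular, they are absolutely
continuous. Near the singular radii we have $\dot e\leq-c|\xi|^2$. This is
a compact family of linear first order differential inequalities for
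the coefficients, which itself depends smoothly on $y$. We mollify the
coefficients near these radii, one-sidedly at the horizons. The
commutator errors tend to zero uniformly by absolute continuity, so the
strict inequalities persist. Let $X$ be the resulting smooth field.

\smallskip
\emph{Step 4: the choice of $w$.}
For $r_1''\leq r\leq r_2''$, take $w=0$. Then $B=0$ and $Z=0$.

Just outside this interval, use Proposition~\ref{l:finsler} to choose
$Q=k\,\partial k+\beta p$ positive definite with positive trace, and take
$$
B=\delta\big((\partial f)v^2+fQ\big).
$$
Then $B\geq0$ and $\Tr B\geq\delta\,\partial f$. The corresponding $w$ is a
linear combination of $f$ and $\partial f$ with smooth coefficients. So
$Z$ is a combination of the derivatives of $f=e^{-1/z}$ of order at most
3, and $Z^2\leq C\,\partial f$.

At all remaining points except null infinity, $\dot e<0$.
There Proposition~\ref{l:finsler} gives $B>0$ with $\Tr B>0$.

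Finally, let $\Lambda=0$ and let $y$ be small. Use linear coordinates
$(\hat K,N,\vartheta)$ on the fibers, where $\vartheta\in\mathbb R^2$ and
$L=|\vartheta|^2$. By~\eqref{e:p-null}, we can choose $w$ so that $B$ has
no $\hat KN$ term. At $y=0$, the null covector $(0,1,0)$ is tangent to the
boundary, so the formulas of Step~3 give $\dot e=0$ on it. Thus the
$N^2$ term of $B$ vanishes at $y=0$. So do the $N\vartheta$ terms, because
$B\geq0$ on the null covectors $(|\vartheta|^2/2,1,\vartheta)$.
By~\eqref{e:boundary-bound}, the rest of $B$ is positive definite in
$(\hat K,\vartheta)$. For $y>0$, the $N\vartheta$ coefficients are $O(y)$.
The $N^2$ coefficient is at least $cy$, as we see by
applying~\eqref{e:boundary-bound} to the null covector
$(\lambda^2/2,1,0)$. Therefore $B\geq0$ for small $y$. At $y=0$, $\Tr B$ is
the trace of the $\vartheta$ block, which is positive.

The conditions $B\geq0$ and $\Tr B>0$ are convex in $w$. We glue the
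local choices by a partition of unity in $r$. As $\Tr B$ is bounded below
away from $[r_1'',r_2'']$, we get $Z^2\leq C\Tr B$ on $M$.
\end{proof}

\subsection{The energy estimates}
We now prove part~1 of both theorems, with $X$ and $w$ as in
Proposition~\ref{l:multiplier}.

Let $T$ be radiative. Then $\Div(T(X,\cdot))=T\cdot B\geq0$. At each point,
$T$ is a sum of squares of null covectors. Indeed, write it as a sum of
squares; if two of the covectors have opposite signs of $p$, a rotation
of this pair makes one of them null, and we repeat. Thus $T(X,Y)\geq0$
for every future causal $Y$, and the flux through $\partial M$ is
nonnegative. The divergence theorem gives Theorem~\ref{t:tensor}, part~1.

Now let $\hat u$ solve~\eqref{e:conformal}. We have $F(\hat u)\geq cm^2$,
so~\eqref{e:divJ} gives
$$
\Div J\geq c(\Tr B)m^2-|Z|m\geq-C.
$$
Since $X$ is timelike, and the last three terms of $J$ are
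$O(|\hat u||\partial\hat u|+|\hat u|^2)$, the flux of $J$ through
$\Sigma_t$ lies between $cE(t)-C$ and $CE(t)+C$. If $Y$ is the future null
generator of $\partial M$, then
$$
J(Y)\geq c(|Y\hat u|^2+m^2)-C(|\hat u||Y\hat u|+m)\geq-C.
$$
The divergence theorem on $\{0\leq t_+\leq t\}$ now gives
$cE(t)\leq CE(0)+C+Ct$. This is Theorem~\ref{t:main}, part~1.

\section{Proof of exponential growth}

Throughout this section $\mathcal D<0$.

\subsection{A growing stress-energy tensor}
We start with the ring of radiation. For an invariant one-form $\Theta$,
put
$$
I(\Theta)=\Big(\int_\Sigma\Theta(\partial_t)\,dV,\
\int_\Sigma\Theta(\partial_\varphi)\,dV\Big)\in\mathbb R^2.
$$
Compactness of supports is understood modulo time translations.

\begin{prop}\label{l:ring}
Let $[r_3,r_4]\subset(r_1,r_2)$ and $U=\{r_3<r<r_4,\ |x|<\delta\}$, with
$\delta>0$ small enough.

1. There is a smooth invariant radiative tensor $T^{\mathrm{ring}}$ on $M$
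which is positive definite on $U$ and vanishes outside $U$.

2. Let $\Theta$ be a smooth invariant one-form, compactly supported in $U$,
with $I(\Theta)=0$. Then $\Theta=\Div T'$ for a smooth invariant
trace-free symmetric tensor $T'$, compactly supported in $U$.
\end{prop}
\begin{proof}
We use Boyer--Lindquist coordinates and look for tensors
$\rho^2\mathsf T$ with $\mathsf T_{rx}=0$. Let $\Gamma$ be the $(t,\varphi)$
block of $\mathsf T$, and let $h=-K^2/\Delta+H^2/\Pi$ be the corresponding
block of $p$. As $h$ is even in $x$, we can write $\partial_xh=xh_1$. We
have
$$
\rho^{-2}\Div(\rho^2\mathsf T)_l
=\partial_i(p^{ij}\mathsf T_{jl})+\tfrac12(\partial_lp^{ij})\mathsf T_{ij}.
$$
So $\rho^2\mathsf T$ is trace-free with divergence $\Theta$ if and only if
\begin{align}
\Delta\mathsf T_{rr}+\Pi\mathsf T_{xx}+h\cdot\Gamma&=0,\label{e:r1}\\
\partial_r(\Delta\mathsf T_{rr})+\tfrac12\Delta'\mathsf T_{rr}
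+\tfrac12\partial_rh\cdot\Gamma&=\rho^{-2}\Theta_r,\label{e:r2}\\
\partial_x(\Pi\mathsf T_{xx})+\tfrac12\Pi'\mathsf T_{xx}
+\tfrac12xh_1\cdot\Gamma&=\rho^{-2}\Theta_x,\label{e:r3}\\
\partial_r(\Delta\mathsf T_{ri})+\partial_x(\Pi\mathsf T_{xi})
&=\rho^{-2}\Theta_i,\quad i=t,\varphi.\label{e:r4}
\end{align}

At $x=0$ we have $h=-\lambda^{-2}(\omega-s_+\eta)(\omega-s_-\eta)$ and
$h_1=2(1-\alpha)\eta^2-4a\omega\eta$. Hence
$$
h(\xi^\pm)=0,\qquad \partial_rh(\xi^\pm)=\pm2s_\pm'/\lambda,\qquad
h_1(\xi^\pm)=2(1-\alpha-2as_\pm)>0,
$$
where the last inequality uses~\eqref{e:delta-bounds}. On $[r_3,r_4]$, both
$s_\pm'$ are positive. So the tensor
$\xi^+\otimes\xi^+/s_+'+\xi^-\otimes\xi^-/s_-'$ is positive definite on the
$(t,\varphi)$ block. It is annihilated by $h$ and $\partial_rh$, and pairs
positively with $h_1$. It follows that for small $|x|$, the forms
$h,\partial_rh,h_1$ are a basis of the quadratic forms in $(\omega,\eta)$.
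The third element of the dual basis is positive definite. Thus $\Gamma$
is determined by its three pairings, which can be prescribed freely. It
is positive definite whenever
\begin{equation}\label{e:gamma-positive}
h_1\cdot\Gamma>C_0\big(|h\cdot\Gamma|+|\partial_rh\cdot\Gamma|\big),
\end{equation}
with $C_0$ independent of $\delta$.

For part~1, put $\mathsf T_{ri}=\mathsf T_{xi}=0$ for $i=t,\varphi$, and on
$U$ take
$$
\mathsf T_{xx}=\chi\beta,\quad \mathsf T_{rr}=\chi^2\beta,\quad
\chi=e^{-1/((r-r_3)(r_4-r))},\quad \beta=e^{-1/(\delta^2-x^2)}.
$$
Define $\Gamma$ by~\eqref{e:r1}--\eqref{e:r3} with $\Theta=0$. The result
extends smoothly by zero outside $U$. Since
$-\beta'/x\geq2\delta^{-4}\beta$, we have
$$
h_1\cdot\Gamma\geq(c\delta^{-4}-C)\chi\beta,\qquad
|h\cdot\Gamma|+|\partial_rh\cdot\Gamma|\leq C\chi\beta,
$$
with constants independent of $\delta$. So~\eqref{e:gamma-positive} holds
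for small $\delta$.

For part~2, the condition $I(\Theta)=0$ says that the right-hand sides
of~\eqref{e:r4} have zero integral in $dr\,dx$. So~\eqref{e:r4} has
compactly supported solutions in the rectangle. Take $\mathsf T_{rr}=0$
and $\mathsf T_{xx}=x\chi_0(x)\,(\rho^{-2}\Theta_x)|_{x=0}$, where
$\chi_0\in C_0^\infty(-\delta,\delta)$ equals 1 near 0. Then~\eqref{e:r3}
holds at $x=0$ for every $\Gamma$. So it can be divided by $x$,
and~\eqref{e:r1}--\eqref{e:r3} determine $\Gamma$.
\end{proof}

Next we fill $M$ with beams of light emitted by the ring. The assumption
$\mathcal D<0$ allows the ring to emit them at no cost in energy or
angular momentum.

\begin{prop}\label{l:steady}
There is a smooth invariant radiative tensor $T_0$ which is positive
definite on all of $M$.
\end{prop}
\begin{proof}
By Proposition~\ref{l:threshold}, there are $r',r''\in(r_1,r_2)$ with
$s_+(r')<s_-(r'')$. Let $r_p$ be a minimum point of $(r^2+a^2)^2/\Delta$,
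and $L_p>a^2$ the minimum. Take $\omega=1$ and $\eta=a$ in~\eqref{e:k}. At
$r_p$ we have $\partial_rk=0$ and $k=\sqrt{L_p}>a$, so
$|q|<2a\sqrt\Delta$ and $r_p\in(r_1,r_2)$. Choose $U$ in
Proposition~\ref{l:ring} with $r',r'',r_p\in(r_3,r_4)$.

We call a future null covector \emph{escaping} if its geodesic reaches
$\partial M$ transversally at a finite value of the parameter. This is an
open condition. Let $f_0\geq0$ be a smooth invariant function, compactly
supported in the set of escaping covectors over $U$. Let $f$ be its
integral along the geodesic flow from the past, so that $\dot f=f_0$. The
function $f$ is smooth and invariant. It has compact support, since the
geodesics issuing from the support of $f_0$ leave $M$ after a bounded
time. Let $d\mu$ be the Lorentz invariant measure on the null cone. The
\emph{beam}
$$
T[f_0]=\int\xi\otimes\xi\,f\,d\mu
$$
is smooth, invariant, nonnegative, and trace-free. It is positive
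definite at each point over which $f$ does not vanish identically. Its
divergence is $-\int\xi f_0\,d\mu$, which is compactly supported in $U$.

Every point of $M$ is reached by a beam. To see this, take a geodesic
through the point with $\omega=1$, $\eta=a$, and $L$ slightly smaller than
$L_p$, moving away from $r_p$. Since $\hat K^2-L\lambda^2>0$ on the whole
closed interval of $y$, the function $r$ is monotone along the geodesic,
and the geodesic is escaping. As $L\uparrow L_p$, it spends an arbitrarily
long time near $r=r_p$ in its past. Meanwhile
$\dot\theta^2\geq L-a^2$, so it crosses the equator inside $U$. We take
$f_0$ positive near the crossing. By compactness, some finite sum $T_1$ of
beams is positive definite on $M$.

The equatorial covectors $\xi^+(r')$, $-\xi^-(r')$, and $-\xi^-(r'')$ are
escaping. Indeed, along their geodesics
$$
\dot y^2=(\omega-s_+\eta)(\omega-s_-\eta).
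$$
By the monotonicity of $s_\pm$, this has a simple zero at the starting
radius. It is positive from there up to and including $r_-$ in the first
case, and $r_+$ in the other two. The three vectors
$$
(\omega,\eta)=(s_+(r'),1),\quad -(s_-(r'),1),\quad -(s_-(r''),1)
$$
generate $\mathbb R^2$ as a convex cone, because
$s_-(r')<s_+(r')<s_-(r'')$. The same is then true for the three vectors
$I(\Div T[f_0])$ obtained from sources $f_0$ concentrated near these
covectors. Adding nonnegative multiples of these beams to $T_1$, we
arrange that $I(\Div T_1)=0$.

Proposition~\ref{l:ring} gives $T'$ with $\Div T'=\Div T_1$. For large $C$,
the tensor $CT^{\mathrm{ring}}-T'$ is nonnegative, and
$T_0=T_1-T'+CT^{\mathrm{ring}}$ has the required properties.
\end{proof}

We can now prove Theorem~\ref{t:tensor}, part~2. For a stationary
trace-free symmetric tensor $S$, put
$\mathcal P_\sigma S=e^{-\sigma t_+}\Div(e^{\sigma t_+}S)$. This is a first
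order operator on $\Sigma$. Let $\mathcal P_\sigma^*$ be its formal adjoint
for some positive definite inner products. Up to bundle isomorphisms,
$\mathcal P_0^*$ is the conformal Killing operator on stationary vector
fields. Its symbol is injective, since the symmetric product of two
nonzero covectors is never a multiple of $\hat g$. Hence
$\mathcal P_\sigma\mathcal P_\sigma^*$ is strongly elliptic, and its
Dirichlet problem is Fredholm of index zero.

For $\sigma=0$, an element of the kernel is a conformal Killing field
which vanishes on $\partial M$. Its extension by zero is a conformal
Killing field on a neighborhood of $M$ which vanishes on an open set, and
so it is zero. Thus the Dirichlet problem is invertible for all small
$\sigma$. Since $\mathcal P_\sigma T_0=O(\sigma)$, elliptic estimates show
that
$$
T_\sigma=T_0-\mathcal P_\sigma^*
(\mathcal P_\sigma\mathcal P_\sigma^*)^{-1}\mathcal P_\sigma T_0
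$$
is smooth and equals $T_0+O(\sigma)$ uniformly. The tensor
$T=e^{\sigma t_+}T_\sigma$ is radiative, and positive definite for small
$\sigma$.

\subsection{Construction of the solution}
Fix a small $\gamma>0$, and let $T$ be the tensor just constructed, with
$\sigma=4\gamma$. From now on we write $t$ for $t_+$. We identify $\Sigma$
with a spherical shell in $\mathbb R^3_z$ and write $dV=\varrho\,dz$. A
tensor has \emph{weight} $\sigma$ if it is $e^{\sigma t}$ times a smooth
stationary tensor. Our solution will oscillate with the ten phases
$$
\Phi=e^{\gamma t}S(z),\qquad
S(z)=(1,\ z_i,\ z_iz_j)_{1\leq i\leq j\leq3}\in\mathbb R^{10}.
$$
The vectors $S,\partial_iS,\partial_i\partial_jS$ form a basis of
$\mathbb R^{10}$ at each point. In particular, $d\Phi$ is injective.

\begin{prop}\label{l:phases}
Let $G$ be a symmetric 2-tensor of weight $\sigma\neq\gamma$ such that
\begin{equation}\label{e:virial}
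\Div\big(G(\partial_t,\cdot)\big)=\gamma\Tr G.
\end{equation}
Then there is a symmetric $10\times10$ matrix function $\mathsf C$ of weight
$\sigma-2\gamma$ with
$$
\sum_{j,l}\mathsf C_{jl}\,d\Phi_j\otimes d\Phi_l=G,\qquad
\Div\Big(\sum_l\mathsf C_{jl}\nabla\Phi_l\Big)=0\quad\text{for all }j.
$$
If $G$ is positive definite, then $\mathsf C$ can be chosen positive
definite.
\end{prop}
\begin{proof}
Write $G=e^{\sigma t}\mathsf G$ and raise one index. We first find a
divergence-free $\mathbb R^{10}$-valued vector field $W$ with
$W^\mu\cdot\partial_\nu\Phi=G^\mu_\nu$. Choose $\mathbb R^{10}$-valued
functions $W_0^i(z)$, $i=1,2,3$, such that
$$
\begin{gathered}
\gamma W_0^i\cdot S=\mathsf G^i_t,\qquad
W_0^i\cdot\partial_lS=\mathsf G^i_l,\\
\sum_iW_0^i\cdot\partial_i\partial_lS
=\sum_i\varrho^{-1}\partial_i(\varrho\,\mathsf G^i_l)
+(\sigma-\gamma)\mathsf G^t_l.
\end{gathered}
$$
This is possible by the basis property of $S$. Put
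$$
W^i=e^{(\sigma-\gamma)t}W_0^i,\qquad
W^t=-{e^{(\sigma-\gamma)t}\over\sigma-\gamma}
\sum_i\varrho^{-1}\partial_i(\varrho W_0^i).
$$
Then $\Div W=0$ and $W^i\cdot\partial_\nu\Phi=G^i_\nu$. Taking the
divergence in $i$ of the second condition and using the third, we get
$W^t\cdot\partial_l\Phi=G^t_l$. Taking the divergence of the first
condition, we see that $W^t\cdot\partial_t\Phi=G^t_t$ is equivalent to
$$
\sigma\mathsf G^t_t+\sum_i\varrho^{-1}\partial_i(\varrho\,\mathsf G^i_t)
=\gamma\Tr\mathsf G,
$$
which is~\eqref{e:virial}.

Now lower the index of $W$, and view $W$ and $Y=d\Phi$ as $10\times4$
matrices, so that $W^TY=G$. With $Y^+=(Y^TY)^{-1}Y^T$ and a constant
$c$, the symmetric matrix
$$
\mathsf C=WY^++(WY^+)^T-(Y^+)^TGY^++ce^{(\sigma-2\gamma)t}(1-YY^+)
$$
satisfies $\mathsf CY=W$, which gives both equations. If $G>0$, then
$\mathsf C$ is positive definite on the range of $Y$, and therefore on
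$\mathbb R^{10}$ for large $c$.
\end{proof}

In view of~\eqref{e:identities}, we call a triple $(m,G,V)$
\emph{admissible} if
\begin{equation}\label{e:admissible}
\tfrac12\Box m-\mathsf Rm-\Tr G=4V,\qquad
\Div G-\tfrac12d\Tr G-\tfrac12\mathsf R\,dm=dV.
\end{equation}
Here $V$ will be the value of $F(\hat u)$. The
equations~\eqref{e:admissible} are linear. For all functions $f$ and $m$,
the triples
\begin{equation}\label{e:triples}
(0,T,0),\qquad(0,-f\hat g,f),\qquad
\big(m,\tfrac16(\nabla^2m-m\Ric),\tfrac1{12}\Box m\big)
\end{equation}
are admissible. For the last one, use
$\Div\nabla^2m=d\Box m+\Ric(\nabla m,\cdot)$ and $\Div\Ric=3\,d\mathsf R$.

\begin{proof}[Proof of Theorem~\ref{t:main}, part~2]
Put $s=e^{-\gamma t}$. We will work in $\{s\leq s_0\}$ for a small $s_0$; a
time translation then gives a solution on $\{t\geq0\}$.

\smallskip
\emph{Step 1: an admissible triple.}
Take $V_{4\gamma}=\varepsilon e^{4\gamma t}$, with $\varepsilon>0$ so small
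that $G_{4\gamma}=T-V_{4\gamma}\hat g$ is positive definite. The triple
$(0,G_{4\gamma},V_{4\gamma})$ is admissible. Since $\partial_t$ is Killing,
both sides of~\eqref{e:virial} for $G_{4\gamma}$ equal
$-4\gamma V_{4\gamma}$.

For a large constant $R$, to be fixed in Step~2, put
$$
m=Re^{2\gamma t},\qquad
G^{\mathrm{slow}}=Re^{2\gamma t}(\gamma^2dt^2+dz^2)+R\gamma^2dt^2.
$$
The two terms of $G^{\mathrm{slow}}$ have weights $2\gamma$ and $0$. By the
third triple in~\eqref{e:triples}, there are $G_\sigma,V_\sigma$ of weights
$\sigma=2\gamma$ and $\sigma=0$ such that
$(m,G^{\mathrm{slow}}+G_{2\gamma}+G_0,V_{2\gamma}+V_0)$ is admissible. We may
add to it $(0,-f\hat g,f)$ with $f$ of weight $\sigma$. This changes
$\Div(G_\sigma(\partial_t,\cdot))-\gamma\Tr G_\sigma$ by
$(4\gamma-\sigma)f$, so we can arrange~\eqref{e:virial} for $G_{2\gamma}$
and $G_0$ as well.

Apply Proposition~\ref{l:phases} to $G_{4\gamma}$, $G_{2\gamma}$, and $G_0$,
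and add the results. We obtain
$$
\mathsf C=s^{-2}\tilde{\mathsf C}(z,s),\qquad V=s^{-4}\tilde V(z,s),
$$
with $\tilde{\mathsf C}$ and $\tilde V$ polynomial in $s^2$, such that
\begin{gather}
\Big(m,\ G^{\mathrm{slow}}+\sum\mathsf C_{jl}\,d\Phi_j\otimes d\Phi_l,\ V\Big)
\quad\text{is admissible},\label{e:final-triple}\\
\Div\sum_l\mathsf C_{jl}\nabla\Phi_l=0\quad\text{for all }j.\label{e:action}
\end{gather}
At $s=0$, we have $\tilde V=\varepsilon$, and $\tilde{\mathsf C}$ is positive
definite and independent of $R$.

\smallskip
\emph{Step 2: the function $\hat u$.}
Every positive definite matrix lies in the interior of a cone generated
by finitely many matrices $\ell\otimes\ell$ with $\ell\in\mathbb Z^{10}$. By
compactness, there is one finite set $\mathcal I\subset\mathbb Z^{10}$,
containing the standard basis, which works for all the matrices
$\tilde{\mathsf C}(z,0)$. On the interior of this cone, a partition of
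unity gives strictly positive coefficients depending smoothly on the
matrix. So for small $s$,
$$
\tilde{\mathsf C}(z,s)=\sum_{\ell\in\mathcal I}a_\ell(z,s)^2\,\ell\otimes\ell,
$$
with smooth $a_\ell>0$. At $s=0$, the functions $a_\ell$ and their first
derivatives do not depend on $R$.

Put $\phi=(1,z,s,(a_\ell)_{\ell\in\mathcal I})$. Choose first $R$ large and
then $s_0$ small. Then on $\Sigma\times[0,s_0]$ we have $\tilde V>0$ and
$m'=R-|\phi|^2>0$, and
$$
g'={1\over m'}\Big(R(dz^2+ds^2)-|d\phi|^2-{(dm')^2\over4m'}\Big)
$$
is a Riemannian metric. By Nash's theorem~\cite{na}, every smooth compact
Riemannian manifold, with or without corners, embeds isometrically in
some $\mathbb R^d$. The map $(x_j)\mapsto d^{-1/2}(e^{i\sqrt d\,x_j})$
immerses $\mathbb R^d$ isometrically in a unit sphere. So there is a smooth
isometric immersion $\Psi$ of $(\Sigma\times[0,s_0],g')$ into a unit
sphere. The map $(\phi,\sqrt{m'}\,\Psi)$ has squared norm $R$ and induces
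the metric $R(dz^2+ds^2)$.

On the compact manifold with corners
$\mathcal N=\Sigma_z\times[0,s_0]_s\times\mathbb T^{10}_\vartheta$, define
$$
\mathcal U=\big(1,\ z,\ s,\ (a_\ell e^{i\ell\cdot\vartheta})_{\ell\in\mathcal I},\
\sqrt{m'}\,\Psi\big)\in\mathbb R^n,
$$
counting each complex entry as two real ones. Since $\mathcal I$ contains
the standard basis, $\mathcal U$ is an embedding. Put
$$
\iota(t,z)=(z,e^{-\gamma t},\Phi(t,z)),\qquad
\hat u=e^{\gamma t}\,\mathcal U\circ\iota.
$$
Then $|\hat u|^2=Re^{2\gamma t}=m$. Using $ds=-\gamma s\,dt$, we also find
$$
\sum_id\hat u_i\otimes d\hat u_i
=G^{\mathrm{slow}}+\sum\mathsf C_{jl}\,d\Phi_j\otimes d\Phi_l.
$$
By~\eqref{e:identities} and~\eqref{e:final-triple},
\begin{equation}\label{e:compat0}
\langle(\Box-\mathsf R)\hat u,\hat u\rangle=4V,\qquad
\langle(\Box-\mathsf R)\hat u,d\hat u\rangle=dV.
\end{equation}
For real functions $A$ and $\psi$, we have
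$\operatorname{Im}(Ae^{-i\psi}\,\Box(Ae^{i\psi}))=\Div(A^2\nabla\psi)$.
So~\eqref{e:action} says that
\begin{equation}\label{e:compat1}
\big\langle(\Box-\mathsf R)\hat u,\
(\partial_{\vartheta_j}\mathcal U)\circ\iota\big\rangle=0
\quad\text{for all }j.
\end{equation}

\smallskip
\emph{Step 3: the potential.}
The map $\iota$ sends $\partial_t$ and $\partial_{z_i}$ to the vector fields
$$
D_t=-\gamma s\,\partial_s+\gamma s^{-1}S\cdot\partial_\vartheta,\qquad
D_i=\partial_{z_i}+s^{-1}\partial_iS\cdot\partial_\vartheta.
$$
The fields $sD_t$ and $sD_i$ are smooth up to $s=0$, and the coefficients
of $\Box-\mathsf R$ depend only on $z$. Therefore
$$
(\Box-\mathsf R)\hat u=e^{3\gamma t}\,\mathcal F\circ\iota
$$
for a smooth map $\mathcal F:\mathcal N\to\mathbb R^n$, which transforms in
the same way as $\mathcal U$ under translations in $\vartheta$. We claim that
\begin{equation}\label{e:compat}
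\langle\mathcal F,\mathcal U\rangle=4\tilde V,\qquad
\langle\mathcal F,d\mathcal U\rangle=d\tilde V\quad\text{on }\mathcal N.
\end{equation}
All these expressions are independent of $\vartheta$ and continuous up to
$s=0$, so it suffices to check them on the image of $\iota$. There the
first identity, and the second one evaluated on $D_t$ and $D_i$, follow
from~\eqref{e:compat0}. The second identity evaluated on
$\partial_{\vartheta_j}$ is~\eqref{e:compat1}. These fields span
$T\mathcal N$ for $s>0$, so~\eqref{e:compat} is proved.

Write $\mathcal U=(1,\mathcal U')$ and $\mathcal F=(\mathcal F_0,\mathcal F')$.
Extend $\tilde V$ from the embedded submanifold $\mathcal U'(\mathcal N)$ to a
smooth function $f_1$ on $\mathbb R^{n-1}$. By~\eqref{e:compat}, the field
$\mathcal F'-\nabla f_1$ is normal to this submanifold. In a tubular
neighborhood, add to $f_1$ the inner product of this field with the
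normal displacement. This gives a smooth function $f$ with
$$
f\circ\mathcal U'=\tilde V>0,\qquad(\nabla f)\circ\mathcal U'=\mathcal F'.
$$
Near the cone over $\mathcal U(\mathcal N)$, put
$F(u_0,u')=u_0^4f(u'/u_0)$. Using a cutoff homogeneous of degree 0, extend
$F$ to a defocusing potential which equals $|u|^4$ away from this cone.
Then $(\nabla_{u'}F)\circ\mathcal U=\mathcal F'$. Euler's relation and the
first identity in~\eqref{e:compat} give
$(\partial_{u_0}F)\circ\mathcal U=\mathcal F_0$. By homogeneity,
$$
\nabla F(\hat u)=e^{3\gamma t}\,\mathcal F\circ\iota=(\Box-\mathsf R)\hat u.
$$
So $\hat u$ solves~\eqref{e:conformal}, and $|\hat u|=\sqrt R\,e^{\gamma t}$.
\end{proof}

\end{document}
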